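# Differentiability and strict concavity of planar directed limit shapes at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider up-right paths in $\mathbb Z^2$ with general i.i.d. weights, assuming $2+\varepsilon$ moments for the positive part and $1+\varepsilon$ for the negative part. At every positive temperature, the limiting free energy is continuously differentiable and strictly concave in the direction. At zero temperature, the shape function is continuously differentiable and can be flat only where it attains its trivial upper bound. In particular, percolation of the maximal weight is the only source of flat segments in the i.i.d. corner growth model.

## 1. Introduction

Let $\omega_z=(\omega_{z,1},\omega_{z,2})$, $z\in\mathbb Z^2$, be i.i.d. random vectors, whose two components may be dependent. The edge from $z$ to $z+e_i$ has weight $\omega_{z,i}$, and $\omega(\pi)$ is the total weight of an up-right path $\pi$. Vertex weights are the case $\omega_{z,1}=\omega_{z,2}$. We assume that, for some $\varepsilon_0\in(0,1)$,
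$$\mathbb E(\omega_{0,i}^+)^{2+\varepsilon_0}+\mathbb E(\omega_{0,i}^-)^{1+\varepsilon_0}<\infty,\qquad i=1,2.\tag{M}$$
For an inverse temperature $\beta\in(0,\infty]$, put
$$G(p,q)=\frac1\beta\log\sum_{\pi:p\to q}e^{\beta\omega(\pi)}\quad(\beta<\infty),\qquad G(p,q)=\max_{\pi:p\to q}\omega(\pi)\quad(\beta=\infty).$$
By superadditivity, $g(z)=\lim_n \mathbb EG(0,nz)/n$ exists. It extends to a concave homogeneous function on the quadrant, finite by Lemma 3 below. Write $\mathsf g(v)=g(v,1-v)$ and $M_i=\operatorname{ess\,sup}\omega_{0,i}$.

**Theorem 1.** *Assume (M).*

*(a) For every $\beta\in(0,\infty]$, $\mathsf g$ is continuously differentiable on $(0,1)$.*

*(b) For every $\beta<\infty$, $\mathsf g$ is strictly concave on $(0,1)$.*

*(c) If $\beta=\infty$ and $\mathsf g$ is affine on a nonempty open interval, then $M_1,M_2<\infty$ and $\mathsf g(v)=M_1v+M_2(1-v)$ on that interval.*

**Corollary 2.**

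1. *For nonconstant vertex weights satisfying (M), the corner growth shape has a flat segment if and only if the maximal weight is an atom of mass greater than the oriented site percolation threshold $\vec p_c$. The percolation cone is then the only flat segment.*
2. *Suppose the vertex weights are atomless, with more than four moments for the positive part and more than two for the negative part. Almost surely, every semi-infinite geodesic has an asymptotic direction, and from each vertex there are one or two such geodesics in each direction.*
3. *Consider a nearest-neighbour random walk on $\mathbb Z$ in a space-time i.i.d. environment, whose log transition probabilities have $1+\varepsilon$ moments. Its quenched rate function is $C^1$ and strictly convex in the interior of its domain.*

*Proof.* For vertex weights with $M_1<\infty$, the set $\{\mathsf g=M_1\}$ is empty, a point, or a nondegenerate interval according as the top atom has mass below, equal to, or above $\vec p_c$ [11, §2.3]. This gives 1. Under the hypotheses of 2, every semi-infinite geodesic other than the axis rays is directed into a face of the shape, and each face receives one or two from each vertex [12, Theorems 3.5 and 4.2]. By 1, the faces are points. For 3, take $\beta=1$ and let the weights be the log transition probabilities. The rate function is then $-\mathsf g$. ∎

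### Previous results and what is new

Explicit formulas for $g$ are known in solvable models, such as [2, 15, 16]. Durrett and Liggett [6] discovered the flat segment caused by percolation. Emrah, Janjigian and Seppäläinen [7] studied flat segments caused by inhomogeneity. They noted in their §1.2 that it was unknown whether percolation is the only mechanism for i.i.d. weights. Regularity of $g$ is a recurring hypothesis in the theory of geodesics and polymer Gibbs measures [8, 10].

The strongest results we know for non-solvable models are these.

- Bakhtin and Dow [3] proved differentiability for polymers in continuous space, where shears are available.
- OpenAI [14] proved, for undirected planar first-passage percolation, strict convexity with exponential weights and differentiability with Gamma weights. A subsequent improvement is mentioned in [12, §1.4].
- Janjigian, Rassoul-Agha and Seppäläinen [11] proved (a) for vertex weights at $\beta=\infty$, with more than four moments on the positive part. They expected that more than two suffice.

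The papers [11, 12] also announce forthcoming work on strict concavity for the zero-temperature corner growth model. We have not seen that work or the improvement of [14].

To our knowledge, at positive temperature neither (a) nor (b) was previously proved or announced for general lattice weights, and no proof of (c) has appeared. At zero temperature, (a) reaches the moment range expected in [11] and also covers edge weights, including directed first-passage percolation. We do not obtain quantitative curvature bounds.

### Method

Suppose there is a flat face. We measure the cost $\sigma(n)$ of crossing a box of size $n$ diagonally, relative to a stationary cocycle. Optimal paths aimed at an end of the face are nearly straight, so long thin tubes are cheap. One tube crosses many boxes, which forces $\sigma(n)$ to decay polynomially. This is impossible at positive temperature. At zero temperature it leaves only the trivial face.

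Several ideas also appear in [14]: cocycle costs, local endpoint corrections, extracting crossings from an extreme direction, and characteristic lengths at a corner. Lemma 13 is a version of its lemma on rare fast crossings. The additional ingredients here are rank-one junctions, which lose no logarithmic entropy at positive temperature, and the tail bound of Lemma 9. For corners, a maximal inequality and a comparison of two widths replace the change of measure and the BK inequality used in [11, 14]. The proof of Theorem 1 is self-contained.

## 2. Tools

By rescaling the weights, assume $\beta\in\{1,\infty\}$. Write $\bigoplus a_k$ for $\log\sum e^{a_k}$ or $\max a_k$, respectively. It exceeds the maximum by at most the logarithm of the number of terms. For a function $F$ on paths and a finite family $\Pi$, put $F(\Pi)=\bigoplus_{\pi\in\Pi}F(\pi)$, with $F(\emptyset)=-\infty$.

The *time* of $z$ is $t(z)=z_1+z_2$. A path from time $a$ to time $b$ uses only weights with times in $[a,b)$. Put $f(z)=\mathbb EG(0,z)$, so $f\le g$. Constants $C$ may change from line to line and never depend on a scale.

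**Switching.** If two paths meet, exchange their continuations after their first common vertex. This operation is injective and preserves total weight. Two paths that exchange their left-right order must meet.

The first lemma is the usual greedy path bound; compare [13].

**Lemma 3.** *Let $V(k,h)\ge0$ satisfy $\mathbb P(V(k,h)>u)\le F(u)$. Suppose the rows $V(k,\cdot)$ with $k$ even are independent, and likewise for $k$ odd. Then*
$$\mathbb E\max\sum_{k=0}^{N-1}V(k,h_k)\le C_HN\int_0^\infty\sqrt{F(u)}\,du,$$
*where the maximum is over integer sequences with $h_0=0$ and $|h_{k+1}-h_k|\le H$.*

*Proof.* First let the variables be indicators of probability at most $p$, and keep rows of one parity. The number of $j$-point subsets of the allowed paths is at most
$$\binom Nj2^j\binom{HN+j}{j}\le(C_HN/j)^{2j}.$$
Thus $\mathbb P(\max\ge j)\le\min\{1,(C_HN\sqrt p/j)^{2j}\}$. The sum over $j\geq1$ is at most $2C_HN\sqrt p$. Apply this to $\mathbf 1\{V>u\}$ and integrate. ∎

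Next comes a rate of convergence in the spirit of Alexander [1].

**Lemma 4.** *There is $\gamma\in(1/2,1)$ such that, for all integers $n,w\ge1$,*
$$\mathbb E\Big[\max\sum_{k=1}^n\big(G(z_{k-1},z_k)-f(z_k-z_{k-1})\big)\Big]^+\le Cnw^\gamma,\tag{1}$$
*where the maximum is over $0=z_0\le\dots\le z_n$ with $t(z_k)=kw$. Moreover,*
$$\mathbb E|G(0,z)-g(z)|\le Ct(z)^\gamma,\qquad \mathbb E\Big[\max_{t(z)=n}\big(G(0,z)-g(z)\big)\Big]^+\le Cn^\gamma.\tag{2}$$

*Proof.* Let $K=K_0w^{1/4}$, with $K_0$ large. Call $z$ bad if $|\omega_z|_\infty>K$. Form $\bar\omega$ by resampling each bad vertex from the law conditioned not to be bad. Then $\bar\omega$ is independent of the bad set and of the original weights on it. Evaluate $\omega$ on an $\bar\omega$-geodesic, or use Jensen's inequality under the $\bar\omega$-polymer measure. This gives $f(z)\ge\bar f(z)-CwK^{-\varepsilon_0}$ when $t(z)=w$.

In the other direction,
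$$\omega_{z,i}-\bar\omega_{z,i}\le V_z:=\mathbf 1\{z\text{ bad}\}\big(\max_j\omega_{z,j}^++\max_j\bar\omega_{z,j}^-\big),$$
and
$$\mathbb P(V_z>2u)\le C\min\{K^{-1-\varepsilon_0},u^{-2-\varepsilon_0}\}+C(Ku)^{-1-\varepsilon_0}\mathbf 1\{u\le K\}.$$
The square root of this bound has integral at most $CK^{-\theta}$ for some $\theta>0$. By Lemma 3, the $V_z$ contribute at most $CnwK^{-\theta}$ to (1).

For $\bar\omega$, changing the weights at one time changes each sum in (1) by at most $2K$. There are $(w+1)^n$ sums. Azuma's inequality bounds their expected positive maximum by $CKn\sqrt{w\log(w+1)}$. This proves (1).

Switching gives $f(z+h)+f(z-h)\le2f(z)$ when $t(h)=0$. Hence (1) with $n=2$ gives $f(2z)\le2f(z)+Ct(z)^\gamma$. Iterating yields $g(z)-f(z)\le Ct(z)^\gamma$. Together with (1) for $n=1$, this proves (2). ∎

The last tool is the Lipschitz percolation argument of [5].

**Lemma 5.** *For every $\rho\ge0$ there is $\varepsilon_\rho>0$ with the following property. Let each site of $\mathbb Z^2$ be closed with probability at most $\varepsilon_\rho$, and let sites at pairwise sup-distance greater than $\rho$ be independent. With probability at least $1-2n6^{-K}$, there are open sites $(k,l_k)$, $1\le k\le n$, with $0\le l_k<K$ and $|l_{k+1}-l_k|\le1$.*

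*Proof.* Consider walks in $\{1,\dots,n\}\times\mathbb Z_{\ge0}$ starting at height zero. They may step by $(\pm1,-1)$ from any site, and by $(0,1)$ from a closed site. If height $K$ is unreachable, take $l_k$ to be the greatest reachable height in column $k$.

Otherwise some self-avoiding walk has $j$ downward steps and $K+j$ upward steps. There are at most $n3^{K+2j}$ candidates. For small $\varepsilon_\rho$, each is allowed with probability at most $18^{-K-j}$. Sum over $j\ge0$. ∎

## 3. Flat faces

Suppose $g$ agrees with a linear function $\ell$ on a cone with nonempty interior. By concavity, $g\le\ell$. Put
$$X(\pi)=\omega(\pi)-\ell(\pi_{\rm end}-\pi_{\rm start}),\qquad X(p,q)=G(p,q)-\ell(q-p).$$

Use coordinates $(t,x)$, where $x=mz_1-m_0t$. Choose integers $0<m_0<m$ so that the slopes $x/t$ on which $g=\ell$ form an interval with endpoints $v_-\le-10$ and $v_+\ge10$. In these coordinates the lattice contains $m\mathbb Z^2$. Its points at each time are $m$ apart, and paths have speed at most $m$. Distances from lines are measured in the $x$ coordinate.

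### 3.1. Crossing costs

The following construction is standard [4, 9, 10].

**Lemma 6.** *On an extended probability space there is a field $\Phi$ whose increments are integrable, have mean zero, and are jointly stationary with $\omega$, such that*
$$\Phi(p)=\bigoplus_{i=1,2}\big(X(p,p+e_i)+\Phi(p+e_i)\big).$$

*Proof.* In the original coordinates, fix a closed axis-parallel square $Q$ inside the open flat cone. Let $Z_N$ be an independent uniform lattice point of $NQ$, and put $\Phi_N(p)=X(p,Z_N)$. For fixed $p$ and large $N$, the recursion holds. In particular,
$$\Phi_N(p)-\Phi_N(p+e_i)\ge X(p,p+e_i).$$
The mean of the left side telescopes along the rows or columns of $NQ$, so it is $O(N^{\gamma-1})$ by (2). The increments are therefore tight.

Take a subsequential weak limit jointly with $\omega$. It is stationary and satisfies the recursion. By Fatou's lemma, $\Phi(0)-\Phi(e_i)$ is integrable with nonpositive mean. For $z$ inside the flat cone, $X(0,nz)\le\Phi(0)-\Phi(nz)$ and $\mathbb EX(0,nz)=o(n)$. So both means vanish. ∎

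Define the *cost* of a family of paths by
$$d(\Pi)=-\bigoplus_{\pi\in\Pi}\big(X(\pi)-\Phi(\pi_{\rm start})+\Phi(\pi_{\rm end})\big).$$
Write $d(p,A)$ for the cost of all paths from $p$ to a point or set $A$ at one later time. The family of all paths from $p$ to a given time has cost zero, so $d(p,A)\ge0$. When $\beta=1$, the numbers $e^{-d(p,A)}$ are transition probabilities of a Markov chain. Also, $\mathbb Ed(p,q)=-\mathbb EX(p,q)$.

For a time $a$, a centre $c\in\mathbb R$ and an integer $n\ge m$, let $A^+=\{t=a+n,\ x\ge c+n\}$ and
$$r^+(a,c,n)=\min\{d(p,A^+):t(p)=a,\ x(p)\le c-n\}.$$
Define $A^-$ and $r^-$ by reflecting these sets about $c$. Put
$$R=r^++r^-,\qquad \sigma(n)=\sup_{a,c}\mathbb ER(a,c,n),\qquad \iota_n(q)=\min_{t(p)=t(q)-n}d(p,q).$$
A crossing can be made between points joined by a slope in $[2,4]$ or $[-4,-2]$. Thus (2) gives $\sigma(n)\le Cn^\gamma$.

**Lemma 7.** *Let $R=R(a,c,n)$, $t(q)=a+n$ and $|x(q)-c|\le n$.*

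*(i) If $t(p)=a$ and $|x(p)-c|\le n$, then $\iota_n(q)\le d(p,q)\le\iota_n(q)+R$.*

*(ii) If $n-n/m\le n'\le n$, then $\iota_n(q)\le\iota_{n'}(q)+R$.*

*(iii) If $\beta=1$, then $R\ge\log4$.*

*Proof.* Let $p^\pm$ attain $r^\pm$, and let $p$ lie to the right of $p^+$ at time $a$. Pair a path from $p^+$ to $A^+$ with an arbitrary path of duration $n$ from $p$, and switch if the latter ends outside $A^+$. This injection shows that
$$d(p,A^+)\le r^+.\tag{3}$$
For $\beta=1$, taking $p=p^-$ gives $e^{-r^+}+e^{-r^-}\le1$, which proves (iii).

If every path from $p$ to $A^+$ meets every path from $p'$ to $q$, then switching and $d(p',A^+)\ge0$ give
$$d(p,q)\le d(p',q)+d(p,A^+).\tag{4}$$
For (i), let $p'$ attain $\iota_n(q)$. If $x(p')\ge x(p)$, use (3) and (4). For (ii), let $p'$ attain $\iota_{n'}(q)$. If $x(p')\ge c$, use (4) with $p=p^+$: at time $t(p')$, paths from $p^+$ have $x\le c-n+m(n-n')\le c$. The remaining cases use $A^-$. ∎

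Define the envelope
$$s(n)=\max\Big\{n^{-\gamma},\ \sup_{n'\ge m}\sigma(n')\min(n/n',n'/n)^\gamma\Big\}.$$
It is finite and satisfies
$$\sigma(n)\le s(n),\qquad s(n')\le s(n)\max(n/n',n'/n)^\gamma.\tag{5}$$
Our goal is to prove $\sigma(n)=o(s(n))$.

### 3.2. Junctions

The cost $d$ is not a local function of the weights. We now construct local quantities that follow it up to errors of order $s$.

A *scale* is a number $w=m^22^j$, $j\ge0$. A *junction* is a lattice point $z$ together with a scale $w$. Its entrance $I(z)$ consists of the lattice points at time $t(z)$ within distance $w$ of $z$. Its exit is $O(z)=I(z)+(w,0)$. For $p\in I(z)$ and $q\in O(z)$, put
$$\operatorname{out}_z(q)=X(z,q),\qquad \operatorname{in}_z(p)=\min_{q'\in O(z)}\big(X(p,q')-X(z,q')\big).$$
Then $\operatorname{in}_z(p)+\operatorname{out}_z(q)\le X(p,q)$.

A *route* from $z$ to $z'$ is a path from $O(z)$ to $I(z')$. Give it weight
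$$Y(\pi)=\operatorname{out}_z(\pi_{\rm start})+X(\pi)+\operatorname{in}_{z'}(\pi_{\rm end}).$$
Write $Y(z,z')$ for the weight of the family of all routes, and set $Y(z,z)=0$. If $\Pi$ ends at the junction where $\Pi'$ starts, let $\Pi\Pi'$ consist of all ways to join their members across that junction. Then
$$Y(\Pi\Pi')\ge Y(\Pi)+Y(\Pi').\tag{6}$$
A pair of junctions $z,z'$ of scales $w,w'$ is *admissible* if
$$t(z'-z)\ge|x(z'-z)|+2\max(w,w').$$

**Lemma 8.** *Let $\Pi$ be a nonempty deterministic family of routes from $z$ to $z'$. Form $\widetilde\Pi$ by prefixing its members in all ways with paths from the point $z$. Then*
$$\mathbb EY(\Pi)\le s(w')-\mathbb Ed(\widetilde\Pi)\le s(w').\tag{7}$$
*If the pair is admissible and $\underline w=\min(w,w')$, then*
$$\mathbb EY(z,z')\ge-C\big(t(z'-z)/\underline w\big)^\gamma s(\underline w).\tag{8}$$

*Proof.* Put $R'=R(t(z'),x(z'),w')$. Lemma 7(i) gives $|\operatorname{in}_{z'}(p)-\Phi(p)+\Phi(z')|\le R'$. Hence
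$$|Y(\Pi)-\Phi(z)+\Phi(z')+d(\widetilde\Pi)|\le R',$$
which proves (7). For the family of all routes,
$$d(\widetilde\Pi)\le d(z,O(z))+\max_{p\in O(z)}d(p,I(z')).$$
An exit is the entrance of a translated junction. So, by (5), both terms are covered by the following estimate for $n\ge w'$:
$$\mathbb E\max\{d(p,I(z')):t(z'-p)=n,\ |x(z'-p)|\le n\}\le C(n/w')^\gamma s(w').$$

To prove it, put $n_0=w'/m$ and $q=z'+(n_0,0)$. Every path from $p$ to $q$ passes through $I(z')$. By Lemma 7(i),
$$d(p,I(z'))+\iota_{n_0}(q)\le d(p,q)\le\iota_{n+n_0}(q)+R(t(p),x(q),n+n_0).$$
Apply Lemma 7(ii) along $n_{j+1}=\min(n_j+\lfloor n_j/m\rfloor,\,n+n_0)$, stopping at $n+n_0$. This sequence grows geometrically until its last step. By (5), the expected errors sum to at most $C(n/w')^\gamma s(w')$. ∎

### 3.3. Corrected weights and their tails

Fix a scale $w$ and write $s=s(w)$. Identify $i=(i_1,i_2)\in\mathbb Z^2$ with the junction of scale $w$ at $(t,x)=wi$. *Layer $a$* consists of the weights with times in $[aw,(a+1)w)$. Put $i^\pm=i\pm(2,0)$ and
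$$\psi^-(i)=\mathbb E[Y(i^-,i)\mid\text{layer }i_1],\qquad \psi^+(i)=\mathbb E[Y(i,i^+)\mid\text{layer }i_1].$$
For a family $\Pi$ of routes from $i$ to $j$, define
$$\widehat Y(\Pi)=\psi^-(i)+Y(\Pi)+\psi^+(j).$$
In particular, $\widehat Y(i,i)=\psi^-(i)+\psi^+(i)$. The variable $\widehat Y(\Pi)$ depends only on weights in layers $i_1,\dots,j_1$ within distance $Cw$ of the routes. For a concatenation at $j$, (6) becomes
$$\widehat Y(\Pi\Pi')\ge\widehat Y(\Pi)+\widehat Y(\Pi')-\widehat Y(j,j).\tag{9}$$

Let $o,o'$ be junctions of scale at least $w$, at most $Nw$ apart in time. Suppose $(o,i^-)$ and $(j^+,o')$ are admissible. Let $\Pi^\sharp$ be the routes from $o$ to $o'$ that contain a member of $\Pi$, or all routes if $i=j$. Concatenate through $o,i^-,i,j,j^+,o'$. The first and last pieces are independent of layers $i_1,\dots,j_1$, so (6) and (8) give
$$\mathbb E[Y(\Pi^\sharp)\mid\text{layers }i_1,\dots,j_1]\ge\widehat Y(\Pi)-CN^\gamma s.\tag{10}$$

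**Lemma 9.** *If $(i,j)$ is admissible or $i=j$, then*
$$\mathbb E|\widehat Y(i,j)|\le C(1+j_1-i_1)^\gamma s.\tag{11}$$
*For $H\ge1$ and $n\ge2$, let $Q_n$ be the maximum of $\widehat Y(i,j)$ over $i_1=0$, $j_1=n$ and $|i_2|,|j_2|\le Hn$. Then*
$$\mathbb P(Q_n>un^\gamma s)\le C_Hu^{-2/\gamma}.\tag{12}$$

*Proof.* Spatial translates of $Q_n$ spaced $C_Hn$ apart are independent. Apply (10) to all the pairs in $K$ such translates, with common $o,o'$ and $N=C_HKn$. Since $\mathbb EY(o,o')\le s$,
$$\mathbb E\max_{k\le K}Q_n^{(k)}\le C_H(Kn)^\gamma s.\tag{13}$$
By (8), $\mathbb EQ_n\ge-Cn^\gamma s$. For independent copies $Q,Q'$ of any integrable variable,
$$\mathbb E\max(Q,Q')\ge\mathbb EQ+\tfrac12\mathbb E|Q-\mathbb EQ|.$$
Thus $\mathbb E|Q_n|\le C_Hn^\gamma s$. For admissible pairs this bounds the positive part of $\widehat Y(i,j)$, while (8) bounds its mean from below. The same two-copy argument applies to $\widehat Y(i,i)$. This proves (11).

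Now (13) also holds for the positive part of the maximum. Markov's inequality and independence give $\mathbb P(Q_n>C_H(Kn)^\gamma s)\le1/K$. Therefore, for a fixed $r\in(1,1/\gamma)$,
$$\|Q_n^+\|_r\le C_Hn^\gamma s.\tag{14}$$

To double the tail exponent, take a $K\times K$ array of independent translates, whose $K$ rows use disjoint sets of layers. Let $V_k$ be the maximum in row $k$, and put $b=(Kn)^\gamma s$. Choose $o,o'$ of scale $w$ on a common line $x=\text{const}$, at times of order $C_HKnw$ before and after the array. By (8) and (10),
$$\mathbb E[\widehat Y(o,o')\mid\text{layers of row }k]\ge V_k-C_Hb.$$
Let $Z=\#\{k:V_k>\tau\}$ and $\lambda=\mathbb EZ$. If $\lambda\ge1$, the binomial variable $Z$ satisfies $\|Z\|_{r/(r-1)}\le C\lambda$. Hölder's inequality and (14) then give
$$(\tau-C_Hb)\lambda\le\mathbb E[\widehat Y(o,o')Z]\le C_Hb\lambda.$$
So $\lambda<1$ when $\tau$ is a sufficiently large multiple of $b$. Each $V_k$ is the maximum of $K$ independent copies of $Q_n$. Hence $\mathbb P(Q_n>\tau)\le2K^{-2}$ for $K\ge2$, which proves (12). ∎

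### 3.4. Long thin tubes are cheap

Let $L\ge30$ be an integer and $A>0$. For integers $a,y$, define the tube
$$\mathcal T(a,y)=\{|x-yw-v_+(t-aw)|\le7mw\}.$$
Let $S(a,y)$ be the following event: for some $i,j$ with $i_1\in[a,a+20]$ and $j_1\in[a+L,a+L+20]$, the routes from $i$ to $j$ inside this tube have $\widehat Y\ge-AL^\gamma s$. Its probability does not depend on $a,y$.

**Proposition 10.** *For every $\varepsilon>0$ there is $A$ such that, for each $L\ge30$, we have $\mathbb P(S(0,0))\ge1-\varepsilon$ at all sufficiently large scales $w$.*

*Proof.* Let $\delta>0$ be small, depending only on $\varepsilon$. Fix $L$, then a large $w$, and let $N\to\infty$ last. The constants $C$ do not depend on $\delta,L,w,N$.

*Step 1: straight paths dominate.* Put $\rho=\delta/(4L)$, and fix a rational $v\in(v_+-\rho,v_+)$. Consider paths from $0$ to $z_N=(NLw,vNLw)$, with $vN$ an integer. Write $\pi(t)$ for the $x$ coordinate of a path, and put $y_a=\pi(aw)/w-v_+a$. Call $\pi$ *straight* if
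$$\sum_{a<NL}|y_{a+1}-y_a|\le\delta N.$$

Let $\phi(u)\ge0$ be the value of $\ell-g$ at $(t,x)=(1,u)$. By convexity and the definition of $v_+$, every possible slope satisfies $(u-v_+)^+\le\rho+C_\rho\phi(u)$. Let $u_a$ be the average slope of $\pi$ in layer $a$. Since $\sum_a(u_a-v_+)\ge-\rho NL$,
$$\sum_a|y_{a+1}-y_a|\le3\rho NL+2C_\rho\sum_a\phi(u_a).$$
A non-straight path therefore has $\sum_a\phi(u_a)\ge c_1N$, where $c_1>0$ does not depend on $w$ or $N$.

For large $w$, (1) shows that the family of non-straight paths has $X\le-c_1Nw/2$ with probability at least $0.9$. By (2), $X(0,z_N)=o(N)$ in probability. So, with probability at least $0.8$, the family of straight paths has $X\ge-Ns$.

*Step 2: select a coarse description.* For a straight path, let $\xi_a$ be an integer nearest to $\pi(aw)/w$. By averaging over $\theta\in[0,1)$, we can choose $\theta$ so that $\eta_k=\lfloor y_{kL}+\theta\rfloor$ satisfies
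$$\eta_0=0,\qquad \sum_k|\eta_{k+1}-\eta_k|\le\delta N.\tag{15}$$
Call $k\in[0,N-2]$ *calm* if the variation of $y_a$ on $[kL,(k+2)L]$ is at most one. At most $2\delta N$ of these indices are not calm.

The *type* of the path records $\eta$, the set of calm indices, and $\xi_a$ for $a\in kL+[0,20]$, $0\le k<N$. There are at most $(CL)^N$ types. Selecting the best type loses nothing if $\beta=\infty$. If $\beta=1$, it loses at most $N\log(CL)$, and $s\ge\log4$ by Lemma 7(iii). Thus, on the event of Step 1, the family $\Pi$ of straight paths of some type satisfies
$$X(\Pi)\ge-CNL^\gamma s.\tag{16}$$

*Step 3: cut the paths by switching.* For $a\in kL+\{0,7,14\}$, consider the admissible pair
$$i=(a,\ \xi_{a+1}\pm2),\qquad j=(a+6,\ \xi_{a+1}\mp2).$$
Use the upper signs if $\xi_{a+6}\ge\xi_{a+1}$, and the lower signs otherwise. Then $O(i)$ and $I(j)$ lie on opposite sides of every path in $\Pi$. For each $0\le k<N$, let $(i^k,j^k)$ be the pair among these three that minimizes $|\widehat Y(i,j)|$.

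Switch a path of $\Pi$ successively with routes from $i^k$ to $j^k$. These routes occupy disjoint time intervals. The result consists of routes from $i^k$ to $j^{k+1}$ and two end pieces. If $k$ is calm, the new route lies in $\mathcal T(kL,\eta_k+\lfloor v_+kL\rfloor)$. Indeed, the original path is within $(m+3)w$ of the tube's axis, and the cutting routes are within $5mw$ of that path.

Let $\Pi_k$ be the family of all routes from $i^k$ to $j^{k+1}$, restricted to this tube when $k$ is calm. Switching is injective and preserves all endpoint terms, so
$$X(\Pi)+\sum_{k=0}^{N-1}\widehat Y(i^k,j^k)\le\sum_{k=0}^{N-2}\widehat Y(\Pi_k)+\mathcal E.\tag{17}$$
Here $\mathcal E$ is the weight of the two end families together with $\psi^+(j^0)+\psi^-(i^{N-1})$. For fixed $L,w$ it ranges over boundedly many local variables near $0$ and $z_N$. Hence $\mathcal E\le Ns$ with probability tending to one.

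*Step 4: bound the gains.* Put $h_k=\lfloor\xi_{kL}/L\rfloor$. This sequence starts at zero and has increments at most $m+2$ in absolute value. We have
$$\widehat Y(\Pi_k)^+\le V_1(k,h_k),\qquad |\widehat Y(i^k,j^k)|\le V_2(k,h_k),$$
with the following definitions.

- $V_1(k,h)$ is the maximum of $\widehat Y(i,j)^+$ over $i_1\in kL+[0,20]$, $j_1\in(k+1)L+[0,20]$ and $|i_2-hL|,|j_2-hL|\le CL$.
- $V_2(k,h)$ is
$$\max_{\xi\in[hL,hL+L)\cap\mathbb Z}\ \min_{a\in kL+\{0,7,14\}}\ \max_{i_1=a,\ |i_2-\xi|\le C,\ \pm}|\widehat Y(i,i+(6,\pm4))|.$$

The three values of $a$ use disjoint layers. By Lemma 9,
$$\mathbb P(V_1+V_2>uL^\gamma s)\le Cu^{-2/\gamma}+CL(uL^\gamma)^{-3}\le C(u^{-2/\gamma}+u^{-3}).$$
Both exponents exceed two, and rows of the same parity are independent. By Lemma 3, with probability at least $0.9$, the sum of $V_1+V_2$ along every possible sequence $(h_k)$ is at most $CNL^\gamma s$. Combining this with (16) and (17), we obtain, with probability at least $1/2$,
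$$\sum_k\widehat Y(\Pi_k)^-\le C_1NL^\gamma s.$$

*Step 5: pass to a fixed location.* Take $A=C_1/\delta$. With probability at least $1/2$, some sequence satisfying (15) makes at least $(1-3\delta)N-1$ of the events $S(kL,\eta_k+\lfloor v_+kL\rfloor)$ occur.

Suppose $\mathbb P(S(0,0))<1-\varepsilon$ and $\delta\le\varepsilon/10$. For a fixed sequence, Hoeffding's inequality on each parity class bounds this probability by $2e^{-\varepsilon^2N/C}$. There are at most $2^{\delta N}\binom{N+\lfloor\delta N\rfloor}{N}$ sequences. For small $\delta$, the union bound tends to zero, a contradiction. ∎

### 3.5. The crossing cost improves itself

**Proposition 11.** $\sigma(n)=o(s(n))$.

*Proof.* We treat $r^+$. The mirror argument, using $v_-$, treats $r^-$.

*Step 1: a percolation of tubes.* Let $B$ be a large integer depending only on $m$. Put
$$L'=L+2B,\qquad h=\lfloor v_+L\rfloor,\qquad \bar v=h/L',$$
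with $L$ large enough that $\bar v\ge4$. At scale $w$, attach to the site $(k,l)$ the junction $u=u(k,l)=(kL',kh+l)$. Call the site *open* if both of the following hold:

- $|\widehat Y(u,u)|\le A's(w)$.
- For each $u'=u(k+1,l')$ with $|l'-l|\le1$, the routes from $u$ to $u'$ within distance $C_2w$ of the line $x=\bar vt+lw$ have $\widehat Y\ge-A'L^\gamma s(w)$.

Here $C_2$ is large and depends only on $m$. The dependence range of these events does not depend on $L,w,A'$.

Suppose $S(kL'+B,kh+l)$ occurs, with junctions $i,j$. Then $(u,i)$ and $(j,u')$ are admissible, and joining the three families gives routes in the required tube. In (9), the four additional terms range over boundedly many variables, each of $L^1$ norm at most $Cs(w)$ by (11).

By Proposition 10, we can therefore choose $A'$, independently of $L$, so that Lemma 5 applies at every scale $w\ge w_*$. The threshold scale $w_*$ may depend on $L$.

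*Step 2: a bound in expectation.* Take a large scale $W$. Put $T=3L'W$ and $w_j=2^{-j}W$ for $0\le j\le J$, where $w_J=w_*$. Let $o,o'$ be the junctions of scale $W$ at
$$(-(m+1)L'W,\ 0),\qquad (T+(m+1)L'W,\ 3hW).$$
Let $\Pi^*$ be the routes between them that stay within $C_3W$ of $x=\bar vt$ during $[(L'+1)W,2L'W]$. Here $C_3$ is a large constant depending only on $m$.

Let $E_j$ be the event in Lemma 5 at scale $w_j$, with $n=3\cdot2^j-2$ and $K=2^j$. Then
$$\mathbb P(E_j^c)\le6\cdot2^j6^{-2^j}.$$
This event belongs to the $\sigma$-field $\mathcal G_j$ of weights with times in $[L'w_j,\,T-L'w_j+w_j)$. These $\sigma$-fields increase with $j$.

On $E_j$, concatenate the tubes along the open sites. By (9), this gives a family between junctions at times $L'w_j$ and $T-L'w_j$, with $\widehat Y\ge-C2^jL^\gamma s(w_j)$. All its extensions to $o,o'$ belong to $\Pi^*$. Thus (10) and (5) give
$$\mathbb E[Y(\Pi^*)\mid\mathcal G_j]\ge-C4^jL^\gamma s(W)\quad\text{on }E_j.$$

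Sum according to the first $j$ for which $E_j$ occurs. The series $\sum_{j\ge1}4^j\mathbb P(E_{j-1}^c)$ is bounded. The probability that no $E_j$ occurs is exponentially small in $W$, while $\|Y(\Pi^*)\|_{1+\varepsilon_0}\le C(LW)^2$ and $s(W)\ge W^{-\gamma}$. Consequently, $\mathbb EY(\Pi^*)\ge-CL^\gamma s(W)$ for large $W$. By (7),
$$\mathbb Ed(\widetilde\Pi^*)\le CL^\gamma s(W).\tag{18}$$

*Step 3: one tube crosses many boxes.* Given a large $n$, choose $W$ with $2C_3W\le n<4C_3W$. The interval $[(L'+1)W,2L'W]$ contains at least $L/C$ consecutive intervals $[a,a+n]$.

Since $\bar v\ge4$, on each of them every path of $\Pi^*$ moves from $x\le c_a-n$ to $x\ge c_a+n$. This holds for any centre $c_a$ within distance $m$ of $\bar v(a+n/2)$. Decomposing paths at the endpoints of these intervals gives
$$d(\widetilde\Pi^*)\ge\sum_a r^+(a,c_a,n).$$
The centres can be chosen so that every $(a,c_a)$ is a lattice translate of any prescribed pair. By stationarity, (18) and (5),
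$$\sup_{a,c}\mathbb Er^+(a,c,n)\le CL^{\gamma-1}s(n)$$
for all large $n$. The constant does not depend on $L$, and $L$ is arbitrarily large. ∎

### 3.6. Proof of Theorem 1(b) and (c)

Choose $n_*$ so that $\sigma(n')\le s(n')/2$ for $n'\ge n_*$. By (5), the terms with $n'\ge n_*$ in the definition of $s(n)$ are at most $s(n)/2$. The remaining terms are $O(n^{-\gamma})$. Hence
$$\sigma(n)\le s(n)\le Cn^{-\gamma}.$$
For $\beta=1$, this contradicts Lemma 7(iii) and proves (b).

Let $\beta=\infty$. Summing Lemma 7(ii) along a geometrically growing sequence gives $\sup_n\mathbb E\iota_n(q)<\infty$. Lemma 7(i) then gives
$$\mathbb EX(p,q)\ge-C_4\quad\text{whenever }t(q-p)\ge\max(m,|x(q-p)|).$$

Fix $z$ with $z_1,z_2>0$, and take $K$ independent spatial translates of $X(0,z)$. Connect the best one to deterministic points $o,o'$ far in the past and future. The connections use weights independent of the selection, so
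$$0\ge\mathbb EX(o,o')\ge\mathbb E\max_{k\le K}X^{(k)}(0,z)-2C_4.$$
Letting $K\to\infty$ gives $M_1z_1+M_2z_2-\ell(z)\le2C_4$. Replacing $z$ by its multiples yields $M_1z_1+M_2z_2\le\ell(z)$. On the flat cone, $\ell(z)=g(z)\le M_1z_1+M_2z_2$. This proves (c). ∎

## 4. Corners

This section uses only Section 2. Suppose $\mathsf g$ is not differentiable at $v\in(0,1)$. Use coordinates $(t,x)$ with $x=z_1-vt$. Lattice points at each time are now one apart, and paths have speed at most one.

Averaging the two extreme supporting functions gives a linear $\ell$ and $\kappa>0$ such that
$$g\le\ell-\kappa|x|,\qquad g=\ell-\kappa|x|+o(|x|)\quad\text{as }x/t\to0.$$
Define $X$ from this $\ell$ as before, and put
$$X_\pm(\pi)=X(\pi)\pm\kappa\,x(\pi_{\rm end}-\pi_{\rm start}).$$
Each of $X,X_+,X_-$ subtracts a linear function that dominates $g$, so (2) bounds their positive parts.

Let $w$ be a large integer, $\theta=(1-\gamma)/2$ and $b=\lceil w^{1+\theta}\rceil$. For $p\le q$, let $\Pi(p,q)$ be the paths from $p$ to $q$ within distance $w/2$ of the segment $[p,q]$. For each fixed $K$,
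$$\mathbb E\big(X(\Pi(p,q))+\kappa|x(q-p)|\big)^-=o(w),\tag{19}$$
uniformly in the following two cases:

- $t(q-p)=b$ and $|x(q-p)|\le Kw$;
- $t(q-p)\le b$ and $|x(q-p)|\le1$.

To see this, cut the segment into $O(b/w)$ pieces of duration at most $w/4$, round their endpoints to the lattice, and apply (2) to each. Rounding costs $O(1)$ per piece, because $g$ is Lipschitz near direction $v$. The total error is $O(w^{\theta+\gamma})+o(w)=o(w)$.

Let $\mathcal L(w,n)$ be the family of paths from time $0$ to time $n$ inside $|x|\le w$. Fix $\varepsilon=\kappa/20$ and $\delta=2^{-12}$, and define
$$T(w)=\min\{n\ge1:\mathbb P(X(\mathcal L(w,n))\ge-\varepsilon w)<\delta\}.$$

**Lemma 12.** *For large $w$, $\ w^{1+\theta}\le T(w)<\infty$.*

*Proof.* The lower bound follows from (19). For finiteness, fix $w$ and divide time into blocks of a large length $n_0$. Each block has a vertex $y$ outside the strip such that any $p,q$ in the strip at its two ends can be joined through either edge leaving $y$.

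Call a block special if removing the strip restriction increases $X$ by at least $c_0$ for every such pair $p,q$. For small $c_0>0$, the blocks are special independently, with probability bounded below:

- If $\beta=1$, it suffices that the finitely many relevant weights be bounded by a large constant.
- If $\beta=\infty$, the weights are not deterministic, since $g$ is not linear. Choose a point $(a_1,a_2)$ of their support and $i$ with $a_i<M_i$. It suffices that $\omega_{y,i}\ge a_i+2c_0$ and that all other relevant weight vectors be sufficiently close to $(a_1,a_2)$.

By (2), the unrestricted paths between the ends of $N$ blocks have $X\le o(N)$ in probability. Therefore $X(\mathcal L(w,Nn_0))\to-\infty$ in probability. ∎

**Lemma 13.** *For fixed $K\ge1$ and $\eta>0$,*
$$\sup_n\mathbb P\big(X_\pm(\mathcal L(Kw,n))>\eta w\big)\to0\quad\text{as }w\to\infty.$$

*Proof.* Suppose the probability for $X_+$ is at least $p_0>0$ along a sequence of pairs $(w,n)$ with $w\to\infty$. On this event, the paths between some pair of endpoints have $X_+>\eta w/2$.

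Choose $M$ so that $(1-p_0)^M$ is below the threshold of Lemma 5 for independent sites, and put $S=4MKw$. To $(k,l)$ attach the box
$$k(n+b)\le t\le k(n+b)+n,\qquad (2k+l)S\le x<(2k+l+1)S.$$
Place $M$ disjoint lattice translates of the strip in it. Call the site open if the event occurs in one of them.

Fix a large $w$ in the sequence and let $N\to\infty$. With probability tending to one, Lemma 5 gives $N$ consecutive open sites of heights below $\lceil\log N\rceil$. Join their successful crossings. Each connection has duration $b$, has displacement in $[0,4S]$, and uses weights independent of all the boxes. By (19), its conditional expected $X_+$ is at least $-\eta w/4$.

So the expected positive maximum of $X_+(p,q)$, over the possible first and last points, is at least $N\eta w/8$. There are only $O(\log N)$ possible first points, so (2) bounds it by $O(N^\gamma\log N)$. This is a contradiction. The proof for $X_-$ is the mirror image. ∎

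**Lemma 14.** *Fix $K\ge1$ and put $T=T(w)$. With probability tending to one, the paths in $\mathcal L(Kw,T)$ that start in $|x|\le w/2$ and leave $|x|\le w$ together have $X\le-\varepsilon w$.*

*Proof.* We first prove an extension estimate. Let $y$ be a lattice point and $b\le n<b+T$. With probability at least $\delta/2$, the paths of duration $n$ from $y$ that stay within $4w$ of $x(y)$ satisfy
$$X_+\ge-3\varepsilon w.\tag{20}$$
Indeed, take a lattice translate of $\mathcal L(w,n-b)$ starting at time $t(y)+b$, centred within one of $x(y)+2w$. By minimality of $T$ and Lemma 13, with probability at least $\delta-o(1)$ some pair of its endpoints has $X\ge-\varepsilon w-o(w)$ and $X_-\le o(w)$. For that pair,
$$X_+=2X-X_-\ge-2\varepsilon w-o(w).$$
Connect $y$ to its first point using (19) and independent weights. The same proof applies to $X_-$, and to paths ending at $y$.

Consider the paths whose first exit is on the right. If it occurs at time $a\in[1,T]$, it occurs at the unique point $y_a$ of that time with $x\in(w,w+1]$. Let $U_a$ be the $X_+$ weight of the family of their initial segments. Let $F_a$ be the event (20) for extensions from $y_a$ to time $T+b$.

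The extended families are disjoint and lie in $\mathcal L(6w,T+b)$. By Lemma 13, with probability tending to one,
$$\bigoplus_{a:\,F_a\text{ occurs}}U_a\le\tfrac72\varepsilon w.\tag{21}$$
Put $\chi(u)=\min(1,e^{u-4\varepsilon w})$ and
$$\lambda_a=\chi\Big(\bigoplus_{a'\le a}U_{a'}\Big)-\chi\Big(\bigoplus_{a'<a}U_{a'}\Big).$$
For every set $J$, we have $\sum_{a\in J}\lambda_a\le\chi(\bigoplus_{a\in J}U_a)$. For $\beta=1$, this follows from $\lambda_a\le e^{U_a-4\varepsilon w}$. For $\beta=\infty$, consider the last $a\in J$ with $\lambda_a>0$. Since $\lambda_a$ is independent of $F_a$, (21) gives
$$\frac\delta2\,\mathbb E\chi\Big(\bigoplus_aU_a\Big)\le\mathbb E\sum_a\lambda_a\mathbf 1_{F_a}\longrightarrow0.$$
Thus $\bigoplus_aU_a\le4\varepsilon w$ with probability tending to one.

Next let $U'_a$ be the $X_+$ weight of all paths from $y_a$ to time $T$ inside $|x|\le Kw$. If some $U'_a$ exceeds $4\varepsilon w$, select the last such $a$ and extend backward to time $1-b$. The selection uses only weights from time $a$ onward, so (20) holds with conditional probability at least $\delta/2$. Lemma 13 therefore gives $\max_aU'_a\le4\varepsilon w$ with probability tending to one. The same holds for $X_-$. It then holds for $X$, since $2X(\Pi)\le X_+(\Pi)+X_-(\Pi)$.

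Every initial segment has displacement at least $w/2$. The paths exiting on the right thus have
$$X\le8\varepsilon w-\kappa w/2=-2\varepsilon w.$$
Treat exits on the left in the same way and combine the two families. ∎

**Proof of Theorem 1(a).** Fix a large integer $K$ with $K^\theta>4$. Put $N=4K$ and $T=T(w)$. We show that, for all large $w$,
$$T(Kw)\le NT(w).\tag{22}$$

For a path in $\mathcal L(Kw,NT)$, let $p_k$ be its point at time $kT$, and put $h_k=\lfloor2x(p_k)/w\rfloor$. For each cell $(k,h)$, fix a lattice translate of $\mathcal L(w,T)$ starting at time $kT$, centred within one of $(h+\frac12)w/2$. Call the cell *cheap* if this translate has $X\ge-\varepsilon w$. Each cell is cheap with probability below $\delta$, independently for different $k$.

Let $X_k$ be the weight of all paths from $p_k$ to $p_{k+1}$ inside $|x|\le Kw$. Apply Lemmas 13 and 14, with $3K$ in place of $K$, to the boundedly many cells. With probability tending to one, for all choices of $(p_k)$,
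$$X_k\le-\kappa|x(p_{k+1}-p_k)|+o(w),$$
and $X_k\le-\varepsilon w+o(w)$ whenever $(k,h_k)$ is not cheap.

If $\sum_k|h_{k+1}-h_k|\ge2N$, the first bound gives $\sum_kX_k\le-\kappa Nw/2+o(w)$. There are at most $(4K+1)16^N$ other sequences $(h_k)$. The probability that one of them has at least $N/2$ cheap cells is at most
$$(4K+1)32^N\delta^{N/2}=(4K+1)2^{-N}<\delta/2.$$
Outside this event, the second bound gives $\sum_kX_k\le-\varepsilon Nw/2+o(w)$ for those sequences.

Combining all choices of $(p_k)$ adds only $O(\log w)$. Therefore, with probability greater than $1-\delta$,
$$X(\mathcal L(Kw,NT))\le-2\varepsilon Kw+o(w)<-\varepsilon Kw.$$
This proves (22). Iterating it and using Lemma 12 gives
$$(K^jw)^{1+\theta}\le T(K^jw)\le(4K)^jT(w)\quad\text{for all }j,$$
which contradicts $K^\theta>4$. So $\mathsf g$ is differentiable on $(0,1)$. A differentiable concave function is continuously differentiable. ∎
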